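\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\sfy}{\mathsf{y}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Disc maps and Reeb flows]{Which diffeomorphisms of the $2$-disc\\ embed into Reeb flows?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an area-preserving diffeomorphism of the closed disc that twists at the boundary, and has no periodic points there, is the return map of a Reeb flow if and only if it has a formal first integral along the boundary. The flow can then be chosen dynamically convex on the $3$-sphere. All diffeomorphisms with a given boundary rotation number are return maps precisely when that number is Diophantine. A generic diffeomorphism is not a return map, and without twist the $\infty$-jet at the boundary does not decide the question.
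\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha$ be a contact form on a closed $3$-manifold $M$. A compact embedded surface $\Sigma\subset M$ is a \emph{global surface of section} for the Reeb flow if it is bounded by periodic orbits, its interior is transverse to the flow, and all other orbits meet that interior in the future and in the past. The flow is then encoded in the return map, a diffeomorphism of $\Int(\Sigma)$ preserving the area form $\rmd\alpha$. Hofer, Wysocki and Zehnder \cite{hwz} found a disc-like surface of section for every contact form on $S^3$ that is \emph{dynamically convex}, meaning that all periodic orbits have Conley--Zehnder index at least~$3$.

We ask which maps of the disc arise as return maps. All maps are $C^\infty$, and $\T=\R/\Z$. We scale the standard area form $\omega$ of $D^2$ to have total area~$1$. In terms of polar coordinates we set $x=\theta/2\pi\in\T$ and $y=1-r^2$, so that $\omega=\rmd x\wedge\rmd y$ and $\partial D^2=\{y=0\}$. Throughout, $\psi$ is a diffeomorphism of $D^2$ preserving $\omega$, and $f$ is its restriction to $\partial D^2$. The rotation number $a$ of $f$ is called the \emph{boundary rotation number} of~$\psi$.

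\begin{defn}\label{defn:embed}
We say that $\psi$ \emph{embeds into a Reeb flow} if there are a contact form $\alpha$ on a closed $3$-manifold, a global surface of section $\Sigma$, and a diffeomorphism $\iota\colon\Int(D^2)\to\Int(\Sigma)$ with $\iota^*\rmd\alpha=\omega$ that conjugates $\psi$ to the return map.
\end{defn}

This notion comes from Albers, Geiges and Zehmisch \cite{agz}. We impose no regularity on $\iota$ at the boundary. The main theorem of \cite{agz} says that the pseudorotations of Fayad--Katok \cite{fk} embed into dynamically convex Reeb flows on~$S^3$. It follows from a sufficient condition on the $\infty$-jet of a generating Hamiltonian along the boundary \cite[Theorem~4.12]{agz}. Maps that are rigid rotations near the boundary had been treated in \cite{abhs,hut}. For surfaces of higher genus there is a flux obstruction \cite{chl}, which has no counterpart on the disc. The opposite problem, to make the return map of a given Reeb flow smooth up to the boundary, is studied by Liu and Salom\~ao \cite{ls}.

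\begin{defn}
A \emph{formal first integral} of $\psi$ is a function $I$, defined near $\partial D^2$, with $I=0$ and $\partial_yI>0$ along $\partial D^2$, such that $I\circ\psi-I$ vanishes to infinite order there.

We say that $\psi$ \emph{twists at the boundary} if, in some area-preserving collar coordinates $(x,y)$, its first component $X$ satisfies $\partial_yX(x,0)\neq0$ for all~$x$.
\end{defn}

Our main result makes no assumption on the dynamics in the interior.

\begin{thm}\label{thm:main}
If the boundary rotation number of $\psi$ is irrational, the following are equivalent:
\begin{itemize}
\item[(i)] $\psi$ embeds into a Reeb flow on some closed $3$-manifold.
\item[(ii)] $\psi$ embeds into the Reeb flow of a dynamically convex contact form defining the standard contact structure on $S^3$.
\item[(iii)] An area-preserving diffeomorphism of $\Int(D^2)$ conjugates $\psi$ to a diffeomorphism of $D^2$ that has a formal first integral.
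\end{itemize}
If $\psi$ twists at the boundary, they are also equivalent to:
\begin{itemize}
\item[(iv)] $\psi$ itself has a formal first integral.
\end{itemize}
\end{thm}

The Fayad--Katok maps have the $\infty$-jet of a rotation along the boundary, so $y$ is a formal first integral, and we recover \cite[Theorem~1.2]{agz}. The substance of the theorem is the implication from (i) to (iv). It turns a conjugacy about whose boundary behaviour nothing is known into a statement about all derivatives at the boundary. For instance, if a twisting map with irrational boundary rotation number embeds, then $f$ is smoothly conjugate to a rotation.

Recall that $a$ is \emph{Diophantine} if $|qa-p|\geq cq^{-N}$ for some $c,N>0$ and all $p\in\Z$, $q\geq1$. The other irrational numbers are called \emph{Liouville}.

\begin{thm}\label{thm:dio}
If the boundary rotation number of $\psi$ is Diophantine, then {\rm (ii)} holds. Every other $a\in\T$ is the boundary rotation number of a map that embeds into no Reeb flow.
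\end{thm}

One might hope that all maps embed generically, or that the twist hypothesis can be dropped from Theorem~\ref{thm:main}, perhaps after replacing (iv) by another condition on the $\infty$-jet. Neither is true.

\begin{thm}\label{thm:sharp}
{\rm (a)} The area-preserving diffeomorphisms of $D^2$ that embed into no Reeb flow contain a $C^\infty$-open and dense set.

{\rm (b)} For every Liouville number $a$ there are two area-preserving diffeomorphisms of $D^2$ with boundary rotation number $a$ and the same $\infty$-jet along $\partial D^2$, of which one embeds into a Reeb flow and the other does not.
\end{thm}

\begin{rem}
For irrational $a$, twisting amounts to the non-vanishing of a single number. Put $b=\partial_yX(\,\cdot\,,0)$. A change of coordinates with differential $\left(\begin{smallmatrix}1&\beta\\0&1\end{smallmatrix}\right)$ along the boundary adds $(\beta\circ f)(f')^{-2}-\beta$ to $b/f'$. By Douady--Yoccoz \cite{dy}, exactly one probability measure $\nu$ annihilates all these functions. By the Hahn--Banach theorem, $\psi$ twists if and only if $\int(b/f')\,\rmd\nu\neq0$. In the remaining irrational cases we have no criterion more explicit than (iii), and for rational $a$ we do not give a characterisation.
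\end{rem}

The positive statements are proved in Section~\ref{section:cuts}, by combining classical normal form arguments with the construction of \cite{agz}. Section~\ref{section:binding} contains the proofs of (i)$\Rightarrow$(iii) and of Theorem~\ref{thm:sharp}(a). In Section~\ref{section:homog} we derive an obstruction from symplectic homogenisation and prove Theorem~\ref{thm:sharp}(b). This also completes the proof of Theorem~\ref{thm:dio}. Section~\ref{section:twist} treats twisting maps.

\section{Formal first integrals and contact cuts}\label{section:cuts}

We write $\phi_H$ for the time-one map of a Hamiltonian $H$, with the convention $\dot x=H_y$, $\dot y=-H_x$, and $R_a=\phi_{ay}$ for the rotation. The cotangent lift of a circle diffeomorphism $g$ is $g^\#(x,y)=(g(x),y/g'(x))$. We freely use that an area-preserving embedding of a collar or an annulus, isotopic to the inclusion, extends to a global one if the complementary areas match. This follows from isotopy extension and Moser's argument.

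\subsection{A normal form}
Let $I$ be a function with $I=0$ and $\partial_yI>0$ on $\{y=0\}$, and write its level sets as graphs $y=\sfy(x,c)$. We call $I$ \emph{normalised} if $\int_\T\sfy(x,c)\,\rmd x=c$. This can be achieved by composing $I$ with a function of one variable. Then
\begin{equation}\label{eqn:aa}
x'=\int_0^x\partial_c\sfy(\xi,I)\,\rmd\xi,\qquad y'=I
\end{equation}
are area-preserving collar coordinates.

\begin{lem}\label{lem:nf}
If $\psi$ has a formal first integral, it is conjugate by an area-preserving diffeomorphism of $D^2$ to $\phi_H$, where $H_s$, $s\in\T$, satisfies $H_s=K(y)+O(y^\infty)$ for a smooth function $K$ with $K(0)=0$.
\end{lem}

\begin{proof}
Extend \eqref{eqn:aa} to $D^2$ and conjugate. Now $\psi=(X,y+O(y^\infty))$, and area preservation gives $\partial_xX=1+O(y^\infty)$. So there is a function $K$ such that $\psi_1=\phi_K^{-1}\circ\psi$ is infinitely tangent to the identity along $\partial D^2$. Near the boundary, $\psi_1$ has a flat generating function. Cutting this off and scaling it to zero, we deform $\psi_1$ into a map supported in the interior, and then into the identity by \cite[Theorem~1.7]{agz}. Thus $\psi_1=\phi_F$, where $F_s$ is flat along $\partial D^2$ and vanishes for $s$ near $0$ and~$1$. Set $H_s=K+F_s\circ\phi_{sK}^{-1}$.
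\end{proof}

\subsection{The contact form}
The next proof is the contact cut \cite{ler} as performed in \cite{agz}.

\begin{prop}\label{prop:cut}
If $\psi$ has a formal first integral, then {\rm (ii)} holds.
\end{prop}

\begin{proof}
Take $H_s$ from Lemma~\ref{lem:nf}, with Hamiltonian vector field $X_s$. Put $\lambda=(1-y)\,\rmd x$ and $\alpha=(h+H_s)\,\rmd s+\lambda$ on $\T\times D^2$, where $h$ is a large integer. Then
\[ \alpha\wedge\rmd\alpha=\bigl(h+H_s+\lambda(X_s)\bigr)\,\rmd s\wedge\omega>0,\]
and $\partial_s+X_s$ spans $\ker\rmd\alpha$. The map $(s,x,y)\mapsto(\sqrt y\,e^{2\pi is},\sqrt{1-y}\,e^{2\pi i(x+hs)})$ identifies $\T\times\Int(D^2)$ with the complement of a circle $B$ in~$S^3$. Near $B$ we have the coordinates $\beta=x+hs$ and $\zeta=\sqrt y\,e^{2\pi is}$, in which
\[ \alpha=(1-y)\,\rmd\beta+\bigl(hy+K(y)+O(y^\infty)\bigr)\,\rmd s .\]
Both $y$ and $y\,\rmd s$ are smooth at $\zeta=0$. So $\alpha$ extends smoothly over $B$, and it is a contact form there because $h+K'(0)>0$. The disc $\{s=0\}$ is a global surface of section with area form $\omega$ and return map~$\psi$. For $h$ large, the Hamiltonians $tH_s$, $t\in[0,1]$, give a path of contact forms from an ellipsoid to $\alpha$. By Gray stability, $\ker\alpha$ is standard.

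A periodic orbit has index at least $3$ if the mean number of turns of the linearised flow per period, in a global frame of $\ker\alpha$, exceeds~$1$. The comparison of frames is invariant under the homotopy just described, so it can be read off from the ellipsoid \cite[Section~5.2]{agz}. For $B$ the number of turns is $1+1/(h+K'(0))$. For an orbit with $k$ returns it is $k(h+1)$ plus the number of turns of the linearised Hamiltonian flow in the standard frame of~$D^2$. The latter is at least $-Ck$, with $C$ independent of~$h$. Hence $\alpha$ is dynamically convex for large~$h$.
\end{proof}

This proves (iv)$\Rightarrow$(iii)$\Rightarrow$(ii)$\Rightarrow$(i) in Theorem~\ref{thm:main}.

\subsection{Diophantine rotation numbers}
The first half of Theorem~\ref{thm:dio} now follows from a well-known fact, cf.~\cite{fkr}. We recall the proof, since we shall use it again.

\begin{lem}\label{lem:dio}
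If $a$ is Diophantine, then $\psi$ has a formal first integral.
\end{lem}

\begin{proof}
By the Herman--Yoccoz theorem \cite{yoc}, $f$ is smoothly conjugate to a rotation. After conjugating by a cotangent lift, $\psi=(x+a+O(y),\,y+O(y^2))$. Suppose that $I=y+O(y^2)$ satisfies $I\circ\psi-I=w(x)y^k+O(y^{k+1})$, where $k\geq2$. The sets $\{I\leq c\}$ and $\{I\circ\psi\leq c\}$ have equal areas. Comparing coefficients of $c^k$ gives $\int w=0$. Solve $u(x+a)-u(x)=-w(x)$ and replace $I$ by $I+uy^k$. Induction and Borel's lemma finish the proof.
\end{proof}

\section{The neighbourhood of the binding}\label{section:binding}

In this section $\psi$ embeds, and we identify $\Int(D^2)$ with $\Int(\Sigma)$. On a tube around $B=\partial\Sigma$ choose coordinates $(\beta,\zeta)\in\T\times\C$, with $\vartheta=\arg\zeta/2\pi$, such that $\Sigma=\{\vartheta=0\}$, $\beta$ increases along the flow, and the flow crosses $\Sigma$ towards increasing~$\vartheta$. By Stokes's theorem, $B$ is oriented as the boundary of $(\Sigma,\rmd\alpha)$. So $\beta-x$ lifts to a real function on the interior of a collar.

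\subsection{The rotation number of the binding}
The flow extends to the torus obtained by blowing up~$B$. Let $\rho$ be the mean increase of $\vartheta$ per unit increase of $\beta$ on that torus. Given $\eta>0$, all orbit segments in a sufficiently thin tube satisfy
\begin{equation}\label{eqn:rho}
|\Delta\vartheta-\rho\,\Delta\beta|\leq\eta\,\Delta\beta+O(1).
\end{equation}
The following argument is modelled on the definition of local rotation sets in \cite{lr}.

\begin{lem}\label{lem:rho}
We have $\rho>0$ and $1/\rho\equiv a$ mod~$1$.
\end{lem}

\begin{proof}
The manifold $M\setminus B$ is the mapping torus of $\psi|_{\Int(D^2)}$. Hence the orbit segment from $z$ to $\psi(z)$ lies in any given tube if $z$ is close enough to $\partial D^2$. Following $\beta$ along these segments singles out a lift of $\psi$ near the boundary. Let $\tilde a$ be the translation number of the corresponding lift of~$f$.

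Fix a thin closed collar $V$. There are arbitrarily long segments $z,\ldots,\psi^n(z)$ in $V$ whose endpoints lie in a fixed compact subset of $\Int(D^2)$. Indeed, if the points that never leave $V$ have positive area, this follows from Poincar\'e recurrence. Otherwise, again by recurrence, almost every point leaves $V$ in both time directions, and we take maximal segments through such points close to $\partial D^2$.

Along these segments $\Delta\vartheta=n$, $0<\Delta\beta=\Delta x+O(1)$ and $|\Delta x-n\tilde a|\leq\eta n+O(1)$, where $\eta$ is arbitrarily small for thin~$V$. Thus $\tilde a\geq0$, and \eqref{eqn:rho} yields $\rho\tilde a=1$.
\end{proof}

\subsection{Irrational rotation numbers}
The implication (i)$\Rightarrow$(iii) is contained in the next proposition. That the return map can be made smooth at such a binding is also shown in \cite{ls}.

\begin{prop}\label{prop:bnf}
If $a$ is irrational, there is an area-preserving diffeomorphism $\Phi$ of $\Int(D^2)$ such that $\Phi\circ\psi\circ\Phi^{-1}$ extends to a diffeomorphism of $D^2$ of the form $\phi_K+O(y^\infty)$, with $K=K(y)$ smooth.
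\end{prop}

\begin{proof}
By Lemma~\ref{lem:rho}, $B$ is elliptic with irrational rotation number. Use the Birkhoff normal form and Borel's lemma. In suitable Darboux coordinates, the local return map of $B$ is then the time-one map of a periodic Hamiltonian $k(J)+F_\beta$, where $J=\pi|\zeta|^2$, $k(0)=0$, and $F_\beta$ is flat at $\zeta=0$. Following the flows gives new coordinates $(\beta,J,\vartheta')$ on a tube with
\[ \rmd\alpha=\rmd J\wedge\rmd\vartheta'-\rmd\bigl(k(J)+F_\beta\bigr)\wedge\rmd\beta .\]
By adding an integer multiple of $J$ to $k$ we arrange that $\vartheta'-\vartheta$ lifts to a bounded real function. Then $k'(0)=\rho>0$.

The functions $(\beta,\,y=k(J)+F_\beta,\,\vartheta')$ are smooth coordinates on the blown-up tube, boundary included, and $J=K(y)+O(y^\infty)$ with $K=k^{-1}$. Since $\rmd\alpha=\rmd\beta\wedge\rmd y+\rmd J\wedge\rmd\vartheta'$, the return map of the annulus $\{\vartheta'=0\}$ is $\phi_K+O(y^\infty)$ in the coordinates $(\beta,y)$.

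Pass to the cyclic cover on which $\vartheta$ is real-valued. An orbit close to $B$ crosses each of $\{\vartheta=0\}$ and $\{\vartheta'=0\}$ exactly once while it is near $B$, and the two crossings are a bounded time apart. This defines an area-preserving conjugacy between the two return maps near~$B$. Extend it to $\Int(D^2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}(a)}
Suppose $f$ has periodic points, of period $q$, and all of them are hyperbolic. Let $x_1,x_2$ be adjacent ones. The linearising coordinate of $f^q$ at $x_i$ extends, by the dynamics, to a positive function $\xi_i$ on the interval between them.

\begin{prop}\label{prop:mather}
If such a map $\psi$ embeds, then $\rmd\log\xi_2/\rmd\log\xi_1$ is constant.
\end{prop}

In other words, the Mather invariant \cite{yoc95} of the interval is trivial. Circle diffeomorphisms as above for which this fails form an open and dense set, and they occur for every rational rotation number: perturb $f$ in a fundamental domain. The restriction $\psi\mapsto f$ is continuous, open and onto the orientation-preserving diffeomorphisms. So the proposition implies Theorem~\ref{thm:sharp}(a) and the rational case of Theorem~\ref{thm:dio}.

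\begin{proof}
The periodic points of $f$ are saddles of $\psi$. Planar saddles are $C^1$-linearisable \cite{har}; choose small linearising boxes around them.

We first show that $B$ is hyperbolic, by measuring the set $V_n$ of points whose first $n$ iterates lie in a thin collar~$V$. (Such areas also serve as an obstruction in \cite{ls}.) An orbit in $V$ enters a box after a bounded time. If it leaves the boxes of a repelling orbit of $f$ within $V$, it reaches those of an attracting orbit after a bounded time, and it stays there until it leaves~$V$. So for large $n$, a point of $V_n$ spends $n/3$ consecutive steps in the boxes of one periodic orbit. Hence the area of $V_n$ decays exponentially.

By Lemma~\ref{lem:rho} and \eqref{eqn:rho}, orbits near $B$ hit $\Sigma$ within a bounded time. If $B$ were not hyperbolic, then for any $\eta>0$ and large $n$, the tube of radius $e^{-\eta n}$ would remain near $B$ for $n+1$ returns. It would thus be swept out by $V_n$ in bounded time, so $V_n$ would have area at least $ce^{-2\eta n}$. This is a contradiction.

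The product of the two $C^1$-linearising coordinates of the return map of $B$ extends to a $C^1$ first integral of the flow near~$B$. Its restriction $u$ to $\Sigma$ is $\psi$-invariant near the boundary. The interior separatrices of $x_1$ and $x_2$ lie in the local stable or unstable manifold of $B$, so on them $u=0$ and $\rmd u\neq0$.

Let $(\xi_i,\eta_i)$ be linearising coordinates at $x_i$, extended along the interval, with $\partial D^2=\{\eta_i=0\}$ and $\psi^q=(\mu_i\xi_i,\eta_i/\mu_i)$. The density of $\omega$ is continuous and invariant, hence constant on $\{\eta_i=0\}$. After scaling, $\eta_i\sim y/|\xi_i'(x)|$ as $y\to0$. By invariance, $|\partial_{\xi_i}u|(0,\eta_i)=\eta_i\,A_i(\log\eta_i)$ with $A_i$ positive, continuous and periodic. Moving a point $(x,y)$ by the dynamics next to a fixed fundamental domain of the separatrix, we obtain, for fixed $x$ and $y\to0$,
\[ \frac{|u(x,y)|}{y}=\frac{\xi_i(x)}{|\xi_i'(x)|}\,A_i\bigl(\log y-\log|\xi_i'(x)|\bigr)+o(1),\qquad i=1,2.\]
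Averaging over $\log y\to-\infty$ shows that $\xi_1/\xi_1'$ and $\xi_2/\xi_2'$ are proportional.
\end{proof}

\section{An obstruction from symplectic homogenisation}\label{section:homog}

\subsection{The obstruction}
Let $\cG$ be the group of time-one maps of compactly supported Hamiltonians on $\T\times\R$. Each $F\in\cG$ has a lift to $\R^2$ and an \emph{action function} $S$, with $\rmd S=F^*(y\,\rmd x)-y\,\rmd x$, both normalised to be trivial at infinity. The \emph{action} of an $F$-invariant essential circle $L$ is
\[ \sigma(L)=\int_z^{F(z)}y\,\rmd x-S(z),\]
where $z\in L$ is arbitrary and the integral is taken along the lift of~$L$. It is invariant under conjugation in~$\cG$. For a level curve of an autonomous Hamiltonian, it is the value of the Hamiltonian.

We use Viterbo's symplectic homogenisation \cite{vit} in the following form.

\begin{thm}[{\cite[Theorems 1.3 and 1.11]{mvz}}]\label{thm:mvz}
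There are functions $\mu_c\colon\cG\to\R$, $c\in\R$, with the following properties:
\begin{itemize}
\item[(a)] $\mu_c$ is invariant under conjugation.
\item[(b)] $|\mu_c(\phi_H\circ F)-\mu_c(F)|\leq\sup|H|$.
\item[(c)] If $F$ preserves the circle $\{y=c\}$, then $\mu_c(F)$ is the action of this circle.
\item[(d)] Let $H$ be time-periodic, with $H_{yy}>0$ and $H=y^2/2$ for large $|y|$. If $F$ is generated by $H$, cut off sufficiently far out, then $\mu_c(F)$ is the value at $c$ of Mather's alpha function of~$H$.
\end{itemize}
\end{thm}

By (a) and (c), $\mu_c(F)=\sigma(L)$ for any invariant essential circle with $\int_Ly\,\rmd x=c$. The use of such functions as symplectic invariants goes back to Siburg \cite{sib}; see also \cite{ber}.

\begin{prop}\label{prop:expansion}
Suppose $\psi$ embeds and $a$ is irrational. If $F\in\cG$ coincides with $\psi$ on a collar $\{0\leq y\leq y_0\}$, there is a smooth function $K$ with
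\[ \mu_c(F)=K(c)+O(c^\infty)\quad\text{as }c\to0^+.\]
\end{prop}

\begin{proof}
Take $\Phi$ and $\psi'=\Phi\psi\Phi^{-1}=\phi_K+O(y^\infty)$ from Proposition~\ref{prop:bnf}. Since $\Phi$ preserves area, $\Phi^*(y\,\rmd x)-y\,\rmd x=\rmd\gamma$ for a function $\gamma$ on the interior of a collar. For small $c$, choose $\chi\in\cG$ equal to $\Phi$ on $\Phi^{-1}\{c/2\leq y\leq2c\}$. Then $F'=\chi F\chi^{-1}$ equals $\psi'$ near $\{y=c\}$. There its lift is the conjugate of the lift of $F$ by a lift of $\Phi$, and its action function is $(S+\gamma\circ F-\gamma)\circ\Phi^{-1}$. Neither depends on~$c$. So after adding a fixed affine function to $K$, they agree with $(x+K'(y),y)$ and $yK'(y)-K(y)$ up to $O(y^\infty)$.

The image of $\{y=c\}$ under $F'$ is the graph of $c+u'(x)$ with $\|u\|_{C^1}=O(c^\infty)$. Compose $F'$ with the time-one map of $u(x)$, cut off for large $|y|$. The result preserves $\{y=c\}$, with action $K(c)+O(c^\infty)$. Now apply (a)--(c).
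\end{proof}

\subsection{A model Hamiltonian}
To prove Theorem~\ref{thm:sharp}(b) we need Hamiltonians with level curves that enclose very little area and yet reach far from the boundary. We build them in the $(u,v)$-plane, with $r^2=u^2+v^2$ and $J=\pi r^2$.

\begin{lem}\label{lem:model}
There are constants $m,R>0$ and $\lambda<1$ and, for every small $\kappa>0$, functions $E_0,E_1,\cJ$ on $\R^2$ and $k$ on $[0,\infty)$ such that:
\begin{itemize}
\item[(a)] $\cJ$ has no critical point except $0$, increases along the positive $u$-axis, and $\{\cJ\leq t\}$ is a disc of area~$t$. We have $E_0=k\circ\cJ$, and $k(t)=t$ for $t\leq1$ and for $t\geq R$.
\item[(b)] $E_0=E_1=\cJ=J$ for $J\geq R$. On a fixed neighbourhood of $0$ the functions $E_0$ and $E_1$ equal the same positive definite quadratic form.
\item[(c)] On $\{J\leq R\}$ and $[0,R]$, respectively, $E_0,E_1$ and $k$ have $C^j$-norms at most $C_j\kappa^{-m}$, for all~$j$.
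\item[(d)] Put $e=\pi\kappa^2$. For $0<t\leq e/4$, the function $E_1$ has a regular level curve $\{E_1=t\}$ around $0$ enclosing area $t$. It has one with $E_1=e$ enclosing area $\lambda e$.
\end{itemize}
\end{lem}

\begin{proof}
Put $\ell=\log(1/\kappa)$. Let $\gamma_1$ be even, non-decreasing in $|u|$, zero for $|u|\leq2$ and $1$ for $|u|\geq3$. Define $\xi$ by $\xi(0)=0$ and $\xi'=\kappa^{1-\gamma_1}$, and set
\[ I=\pi\bigl(\xi(u)^2+v^2/\xi'(u)^2\bigr).\]
The map $(\xi,v/\xi')$ preserves area, so $\{I\leq t\}$ has area~$t$. Also $I>1$ for $r\geq5$. Let $\gamma_2(r)$ be convex, zero for $r\leq5$, with $\gamma_2(6)=1$. Let $\chi(r)\geq 0$ equal $1$ for $r\leq6$ and $0$ for $r\geq7$. On $\{r\leq8\}$ put
\[ E=\chi I+W,\qquad W=\kappa^{-4\gamma_2(r)}-1,\qquad Z=u\,\partial_u+\ell^2v\,\partial_v.\]
We have $|\xi|\leq|u|\xi'\leq C\ell|\xi|$ and $|\xi^{(j+1)}|\leq C_j\ell^j\xi'$. This gives $ZI\geq2I$ and $|Z^jI|\leq\ell^{C_j}I$. Convexity of $\gamma_2$ gives $ZW\geq W$. Moreover, $|Z^jW|\leq\ell^{C_j}(W+1)$, and $W\geq\kappa^{-4}-1$ dominates $\chi I$ and its derivatives for $r\geq6$. Therefore
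\[ Z\log E\geq1/2,\qquad|Z^j\log E|\leq\ell^{C_j}\quad(j\geq1).\]
In particular, the sublevel sets of $E$ are discs.

Let $A(\tau)$ be the area of $\{\log E\leq\tau\}$, and put $\tilde Z=Z/(Z\log E)$. The $\tau$-derivative of the integral of a function $g$ over this set is the integral of $\operatorname{div}(g\tilde Z)$. Hence $|A^{(j)}|\leq\ell^{C_j}$. Writing $A'$ as the flux of $\tilde Z$ through the level curve gives $A'\geq A/\ell^{C}$. Set $\cJ=A(\log E)$ and $k=\exp\circ A^{-1}$. Then $k(t)=t$ for $t\leq1$, and for $t\geq1$ the derivatives of $k$ are bounded by $\ell^{C_j}\max E$.

For $r\geq7$ we have $\cJ=J$, and we extend $\cJ$ by~$J$. Using a fixed cut-off function on $[49\pi,64\pi]$, change $k$ into the identity for $t\geq R=64\pi$. Put $E_0=k\circ\cJ$. Since $\max E$ is bounded by a fixed power of $1/\kappa$, (c) holds for $E_0$ and~$k$.

Finally, put $E_1=E_0+\kappa^2\zeta$. Here $\zeta$ is a fixed function supported in $\{r\leq5\}$. On the square $|u|,|v|\leq1$ it is an even function of $u$ that vanishes for $|u|\leq1/2$ and increases strictly for $u\geq1/2$. On this square $E_1=\kappa^2\bigl(\pi u^2+\pi v^2/\kappa^4+\zeta(u)\bigr)$, and (d) follows.
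\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}(b)}
We use successive conjugations in the manner of Anosov--Katok \cite{ak}. We construct maps $\psi_n=\Phi_n\phi_{K_n}\Phi_n^{-1}$, where $\Phi_n$ is an area-preserving diffeomorphism of $D^2$ and $K_n(y)=ay$ near $y=0$. Start with $\Phi_1=\id$ and $K_1=ay$.

At step $n$, choose $y_n<1/\pi$ so small that $K_n=ay$ on $V_n=\{y\leq Ry_n\}$, that $V_n$ and $\Phi_n(V_n)$ lie in $\{y\leq1/(n+1)\}$, and that $\Phi_n(V_n)$ misses the curves and the supports of the maps $\chi_j$, $j<n$, introduced below. Choose $p/q$ close to $a$, and put $\delta=a-p/q$ and $\kappa=|\delta|^{1/2m}$. Pull back the functions of Lemma~\ref{lem:model} to $V_n$ by the map sending $(x,y)$ to the point with $J=y/y_n$ and polar angle $2\pi qx$. They become smooth on $V_n$, since they are quadratic near~$0$.

Action-angle coordinates for $y_n\cJ$, with the angle measured from $\{x=0\}$, give an area-preserving diffeomorphism $\varphi$ of $D^2$. It is supported in $V_n$, commutes with $R_{1/q}$, and satisfies $y_n\cJ\circ\varphi=y$ on~$V_n$. Set
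\[ \Phi_{n+1}=\Phi_n\varphi,\qquad K_{n+1}=\tfrac pq\,y+\delta y_nk(y/y_n)\ \text{ on }V_n,\qquad H_i=\delta y_nE_i,\]
and $K_{n+1}=K_n$ elsewhere. On $\Phi_n(V_n)$ we then have $\psi_{n+1}=\Phi_nR_{p/q}\phi_{H_0}\Phi_n^{-1}$. The map $\chi_n=\Phi_n\phi_{H_0}^{-1}\phi_{H_1}\Phi_n^{-1}$, extended by the identity, has compact support in $\Int(D^2)$.

By (c), the $C^{n+1}$-norms of $H_0$, $H_1$ and $K_{n+1}-K_n$ are at most $Cq^{n+1}|\delta|^{1/2}$, with $C$ independent of $p/q$. Since $a$ is Liouville, we can make $\psi_{n+1}-\psi_n$, $\chi_n-\id$ and $K_{n+1}-K_n$ smaller than $2^{-n}$ in~$C^n$.

The limit $\psi=\lim\psi_n$ has boundary rotation number~$a$. The sequences $\Phi_n^{\pm1}$ are eventually constant on compact subsets of $\Int(D^2)$. So on the interior $\psi$ is conjugate to $\phi_{K_\infty}$, where $K_\infty=\lim K_n$, and $\psi$ embeds by Proposition~\ref{prop:cut}.

The $\chi_n$ have disjoint supports, and their product $\chi$ is infinitely tangent to the identity along $\partial D^2$. Hence $\psi'=\psi\circ\chi$ has the same $\infty$-jet as~$\psi$. Consider the images under $\Phi_n$ of the curves $\{E_1=t\}$ with $t\in[e/8,e/4]$ or $t=e$. On an annulus containing them, $\psi'=\Phi_nR_{p/q}\phi_{H_1}\Phi_n^{-1}$, so they are invariant. If such a curve encloses area $c$ with the boundary, its action, for the lift with translation number $a$, is $\frac pqc+\delta y_nt+C_n$, where $C_n$ does not depend on the curve. By (d) this equals
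\[ ac+C_n\ \ \text{for }c\in[y_ne/8,\,y_ne/4],\qquad ac+C_n+(1-\lambda)\delta y_ne\ \ \text{for }c=\lambda y_ne.\]

Suppose $\psi'$ embeds. By Proposition~\ref{prop:expansion}, these actions equal $K(c)+O(c^\infty)$ for a smooth~$K$. The first formula, on intervals tending to $0$, forces $K(c)-ac-K(0)$ to be flat. The second then gives $\delta=O((y_ne)^\infty)$. But $|\delta|=\kappa^{2m}\geq(y_ne)^m$. This contradiction completes the proofs of Theorems \ref{thm:sharp} and~\ref{thm:dio}.\qed

\section{Twisting maps}\label{section:twist}

It remains to prove (i)$\Rightarrow$(iv). Suppose that $\psi$ embeds and twists at the boundary. By Lemma~\ref{lem:dio} we may assume that $a$ is Liouville. Conditions (iii) and (iv) are unchanged under $\psi\mapsto\psi^{-1}$, so we may work in coordinates with $\partial_yX>0$.

We shall construct approximate first integrals at every small scale. The twist makes them essentially unique, and this forces them to converge.

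\subsection{Mather's function}
Extend $\psi$ from a thin collar to a monotone twist map of a closed annulus. By Moser's theorem \cite{mos}, such a map is generated by a time-periodic Hamiltonian $H$ with $H_{yy}>0$ whose flow preserves the boundary circles. We normalise $H=0$ on $\{y=0\}$ and extend $H$ to $\T\times\R$ as in Theorem~\ref{thm:mvz}(d). From now on $\psi=\phi_H$, and $a\in\R$ is the translation number of the corresponding lift of~$f$.

For integers $p$ and $q\geq1$, let $G=(X,Y)$ be the lift of $\psi^q$ followed by translation by $-p$, and put $\theta=qa-p$. Write
\[ G(x,0)=(g(x),0),\qquad v=g-\id,\qquad b=\partial_yX(\,\cdot\,,0).\]
Let $S$ be the primitive of $Y\,\rmd X-y\,\rmd x$ vanishing on $\{y=0\}$. Then
\begin{equation}\label{eqn:taylor}
X=x+v+by+O(y^2),\qquad S=\frac{b}{2g'}\,y^2+O(y^3).
\end{equation}
Let $h_q(x,X)$ be the minimal Lagrangian action of paths in $\R$ from $x$ at time $0$ to $X$ at time~$q$. Mather's alpha function \cite{mat} is
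\[ \cA(c)=\lim_{q\to\infty}\tfrac1q\max_{x,X}\bigl(c(X-x)-h_q(x,X)\bigr).\]
Put $\cA_G(c)=q\cA(c)-pc$. For a function $P$ on $\T$ with mean $\bar P$, set
\[ \sigma_P(x)=\int_x^{X(x,P(x))}P-S(x,P(x)).\]

\begin{lem}\label{lem:test}
We have $\min\sigma_P\leq\cA_G(\bar P)\leq\max\sigma_P$. If $X(x_0,y_0)=x_0$, then $\cA_G\geq-S(x_0,y_0)$.
\end{lem}

\begin{proof}
Put $\Delta(x,X)=\int_x^XP-h_q(x,X+p)$. Then $\cA_G(\bar P)$ is the limit of $\frac1n\max\sum_{i<n}\Delta(x_i,x_{i+1})$. For given $X$, the function $\Delta(\,\cdot\,,X)$ attains its maximum at some~$x$. By the first variation formula, the minimising path is the orbit of $(x,P(x))$, so the maximum equals $\sigma_P(x)$. This gives the upper bound. Choosing the $x_i$ backwards in this way gives the lower bound. For the last claim take $x_i=x_0$ for all~$i$.
\end{proof}

By Proposition~\ref{prop:expansion} and Theorem~\ref{thm:mvz}(d), $\cA(c)=K(c)+O(c^\infty)$ as $c\to0^+$. Lemma~\ref{lem:test} with constant $P$ and large $q$ shows that $K(0)=0$ and $K'(0)=a$. With $\tau=K''(0)$ and $K_G(c)=qK(c)-pc$ we obtain
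\begin{equation}\label{eqn:AG}
\cA_G(c)=K_G(c)+q\,O(c^\infty)=\theta c+\tfrac12q\tau c^2+q\,O(c^3)\qquad(c\geq0).
\end{equation}

\begin{lem}\label{lem:poly}
There are constants $c,c_k$ such that $b\geq(2q)^{-c}$, and such that on the strip $|y|\leq(2q)^{-c}$ the $k$-th derivatives of $\psi^j$, $|j|\leq q$, are bounded by $(2q)^{c_k}$.
\end{lem}

\begin{proof}
By a theorem of Watanabe \cite{wat}, $\|Df^{\pm j}\|=O(j^2)$ for every $C^2$ circle diffeomorphism without periodic points. Along $\{y=0\}$, the matrix $D\psi^j$ is triangular with diagonal entries $(Df^j)^{\pm1}$ and corner entry
\[ b_j=\sum_{i=0}^{j-1}\frac{Df^j}{Df^{i+1}\,Df^i}\;b_1\circ f^i,\qquad b_1>0.\]
This gives the bound on $b=b_q$, and a polynomial bound $\Gamma$ for the $D\psi^j(x,0)$. Suppose $\|D\psi^i\|\leq2\Gamma$ on a strip for $i<j$. By variation of constants, $\|D\psi^j(x,y)\|\leq\Gamma+Cq\Gamma^3|y|$ there, which is at most $2\Gamma$ on a polynomially thin strip. For $k\geq2$, the derivative $D^k\psi^j$ is a sum of $j$ terms, each a polynomial in derivatives of lower order of the iterates. Induction on $k$ concludes the proof.
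\end{proof}

\subsection{Slow functions}
Fix a sequence $\eps=\eps_\nu\to0^+$. All objects may now depend on $\nu$, and all assertions are meant for large~$\nu$. A sequence of numbers is \emph{slow} if it is $O(\eps^{-\eta})$ for every $\eta>0$, and \emph{negligible} if it is $O(\eps^N)$ for every~$N$. The letter $\Lambda$ denotes a slow sequence $\geq1$ that may change from one occurrence to the next.

A sequence of functions on $\T$ is slow, or negligible, if each of its $C^k$-norms is. A sequence of functions of $(x,y)$ is slow if it has slow $C^k$-norms on some strip $|y|\leq1/\Lambda$. It is negligible if, in addition, its Taylor coefficients along $\{y=0\}$ are negligible. By Taylor's theorem and the interpolation inequality
\begin{equation}\label{eqn:interpol}
\|u\|_{C^j}\leq C\|u\|_{C^0}^{1-j/k}\|u\|_{C^k}^{j/k},
\end{equation}
this is equivalent to its values being uniformly negligible on $0\leq y\leq\eps^c$ for one, and then every, $c>0$.

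Slowness is preserved by algebraic operations, composition and the implicit function theorem, as long as the relevant denominators are at least $1/\Lambda$. A power series with slow coefficients is realised by a slow function. Indeed, truncate it at an order $k(\nu)\to\infty$ growing so slowly that the retained coefficients have $C^{k(\nu)}$-norm at most $\eps^{-1/k(\nu)}$.

If $q$ is slow and $|\theta|\leq1$, then $G^{\pm1}$ is slow and $b\geq1/\Lambda$ by Lemma~\ref{lem:poly}. A \emph{slow integral} of $G$ is a slow function $I$ with $I=0$ and $\partial_yI\geq1/\Lambda$ on $\{y=0\}$ such that $I\circ G-I$ is negligible. Normalising $I$ preserves these properties. The case $G=\psi$ is included.

\begin{lem}\label{lem:unique}
Two normalised slow integrals $I,J$ of $G$ differ by a negligible function.
\end{lem}

\begin{proof}
The coordinates \eqref{eqn:aa} for $I$ are slow. In them, $G=(x+\Omega(y),y)$ up to negligible terms, as in Lemma~\ref{lem:nf}. The change of coordinates is a cotangent lift, which keeps $b\geq1/\Lambda$, followed by a map with differential $\left(\begin{smallmatrix}1&\beta\\0&1\end{smallmatrix}\right)$ along $\{y=0\}$. The latter adds $\beta\circ g-\beta$ to $b$, up to negligible terms, and this has negligible mean. Hence $\Omega'(0)\geq1/\Lambda$.

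Fix $N\geq 2$ and a prime $m\in[\eps^{-N},2\eps^{-N}]$. Every $y\in[0,\eps]$ is within $\Lambda\eps^N$ of some $y_1\geq0$ with $\Omega(y_1)\in\frac1m\Z\setminus\Z$. Up to a negligible error, $J(\,\cdot\,,y_1)$ is invariant under translation by $\Omega(y_1)$, and hence by all multiples of $1/m$. So $J(\,\cdot\,,y)$ has oscillation at most $\Lambda\eps^N$. Thus $J$ is a function of $y$ up to a negligible error, and the normalisation identifies this function as~$y$.
\end{proof}

\subsection{Resonant scales}
In this subsection $q$ is slow and $|\theta|\leq\eps$.

\begin{lem}\label{lem:small}
We have $\tau>0$ and $\|v\|_{C^0}\leq\eps^{1/3}$.
\end{lem}

\begin{proof}
The function $v$ has the sign of $\theta$, and $\min|v|\leq|\theta|$. The remainders in \eqref{eqn:taylor} have slow constants. We treat the two signs separately.

\emph{The case $\theta<0$.} Where $|v(x_0)|\leq|\theta|$, we find $y_0=O(\Lambda\theta)$ with $X(x_0,y_0)=x_0$. So $\cA_G\geq-\Lambda\theta^2$ by Lemma~\ref{lem:test}. At $c=|\theta|^{3/4}$ this contradicts \eqref{eqn:AG} unless $\tau>0$.

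Now take $P=-tv$. There is a slow $\Lambda_0$ such that for $0<t\leq\Lambda_0^{-2}$ we have $X\leq x+v(x)/2$,
\[ \int_x^XP\leq-tv(x)^2/\Lambda_0\qquad\text{and}\qquad|S|\leq\Lambda_0t^2v(x)^2.\]
Thus $\sigma_P\leq0$, and $\cA_G(c)\leq0$ for $0<c\leq\Lambda_0^{-2}\int|v|$. Since $\cA_G(\eps^{3/4})>0$ by \eqref{eqn:AG}, we get $\|v\|_{C^0}^2\leq\Lambda\int|v|\leq\Lambda\eps^{3/4}$.

\emph{The case $\theta>0$.} Since $v>0$, we have $|v'|^2\leq2\|v''\|v$. For $s=\eps^{1/2}$ or $s=2\eps^{1/2}$, put
\[ m=v+s,\qquad n=\sqrt{v+s^2}.\]
Then $|v'|\leq\Lambda n$, $m\leq\Lambda n$, $n\leq\sqrt m$, and the derivatives of $m$, $n$, $\sqrt m$ are bounded by~$\Lambda$. Let $P=P_s$ be the positive solution of
\[ vP+\tfrac12bP^2=s^2.\]
The function $v+bP=\sqrt{v^2+2bs^2}$ lies between $m/\Lambda$ and $\Lambda m$, and so does $s^2/P$. Differentiating the equation gives $|P'|\leq\Lambda s^2n/m^2$.

Let $Z=\Lambda_1s^2n/m$, with a slow $\Lambda_1$ to be chosen. Then $Z\leq\Lambda_1s^{3/2}$, so the following $\Lambda$'s do not depend on~$\Lambda_1$. For $y=P(x)\pm Z(x)$ we have $|y|\leq\Lambda s$, $|X-g(x)|\leq\Lambda s$ and $m/\Lambda\leq X-x\leq\Lambda m$.

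On $[x,X]$ we have $n\leq\Lambda n(x)$ and $m(x)/\Lambda\leq m\leq\Lambda m(x)$. The upper bounds follow from the bounds on the derivatives. For the lower bound, $x'\in[x,g(x)]$ satisfies
\[ v(x')\geq(x'-x)/\Lambda+g(x)-x'\geq v(x)/\Lambda,\]
and beyond $g(x)$ the function $\sqrt m\geq\sqrt s$ changes by at most $\Lambda s$. With \eqref{eqn:taylor} and $1/g'=1+O(\Lambda n)$ it follows that
\begin{align*}
\sigma_{P\pm Z}(x)&=(v+by)P-\tfrac12by^2\pm\int_x^XZ+O(\Lambda s^2n)\\
&=s^2-\tfrac12bZ^2\pm\int_x^XZ+O(\Lambda s^2n).
\end{align*}
Here $bZ^2\leq\Lambda\Lambda_1^2s^{1/2}\cdot s^2n\leq s^2n$. On an initial part of $[x,X]$ of length $m(x)/\Lambda$ we have $n\geq n(x)/2$, so $\int_x^XZ\geq\Lambda_1s^2n(x)/\Lambda$. For $\Lambda_1$ large, Lemma~\ref{lem:test} therefore yields
\[ \cA_G(\bar P-\bar Z)\leq s^2\leq\cA_G(\bar P+\bar Z).\]
For $0\leq c\leq\Lambda s$, \eqref{eqn:AG} reads $\cA_G(c)=\frac12q\tau c^2+O(\Lambda s^3)$. The right-hand inequality gives $\tau>0$ and $\bar P-\bar Z>0$, and then both inequalities give
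\begin{equation}\label{eqn:mean}
\bigl|\bar P_s-s\sqrt{2/q\tau}\bigr|\leq\bar Z+\Lambda s^2.
\end{equation}

Fix $s=\eps^{1/2}$. The function $y\mapsto vy+\frac12by^2$ takes the values $4s^2$ at $P_{2s}$ and $4s^2-2vP_s$ at $2P_s$, and its derivative in between is at most $\Lambda m$. So $P_{2s}-2P_s\geq s^2v/(\Lambda m^2)$. Comparing \eqref{eqn:mean} for $s$ and $2s$, we obtain
\[ \int\frac v{m^2}\leq\Lambda\int\frac nm+\Lambda.\]
Since $\Lambda n/m\leq\Lambda\sqrt v/m+\Lambda\leq v/2m^2+\Lambda^2+\Lambda$, the integral on the left is slow. If $v$ took the value $s$, it would lie in $[s/2,2s]$ on an interval of length $\sqrt s/\Lambda$, and that integral would be at least $s^{-1/2}/\Lambda$. As $\min v<s$, we conclude that $v<s$ everywhere.
\end{proof}

\begin{prop}\label{prop:res}
If $q$ is slow and $|\theta|\leq\eps$, then $\psi$ has a slow integral.
\end{prop}

\begin{proof}
\emph{Step 1: an autonomous Hamiltonian.} Put $\kappa=\eps^{1/4}$. By Lemma~\ref{lem:small} and \eqref{eqn:interpol}, $v/\kappa$ is bounded in every~$C^k$. The family
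\[ G_t=(\id+tv/\kappa)^\#\circ(g^\#)^{-1}\circ G\]
is slow in $(x,y,t)$, and $G_\kappa=G$. On formal series in $(y,t)$ with coefficients in $C^\infty(\T)$, the operator $G_t^*-1$ raises the total degree. Hence $\log G_t^*$ is a formal vector field with slow coefficients. Its formal flow is polynomial in time at each order. This flow preserves the area form and the ideal $(y)$ at integer times, and hence at all times. So the vector field has a formal Hamiltonian divisible by~$y$.

Realise this by a slow function $\hat H(x,y,t)$ divisible by~$y$. On a region $|y|,|t|\leq1/\Lambda$, its vector field is $C^1$-small after a slow rescaling of $y$. So its time-one map is slow, and it has the Taylor series of~$G_t$. Setting $t=\kappa$, we get a slow function $\hat H(x,y)$ such that $G-\phi_{\hat H}$ is negligible and, along $\{y=0\}$,
\[ \hat H=0,\qquad\hat H_y=O(\Lambda\kappa),\qquad\hat H_{yy}=b/g'+O(\Lambda\kappa)\geq1/\Lambda .\]

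By the Morse lemma with parameter, $\hat H=V(x)+z^2$. Here $V=O(\Lambda\kappa^2)$, and $z$ is a slow function with $\partial_yz\geq1/\Lambda$ that vanishes on a curve $y=O(\Lambda\kappa)$. Write the inverse as $y=\sfy(x,z)$. Since $\tau>0$, we can likewise write $K_G(c)=V_0+\zeta^2$, with $V_0=O(\Lambda\kappa^2)$ and $c=\mathsf c(\zeta)$ slow and increasing. Put $W=V-V_0$.

\emph{Step 2: $W$ is negligible.} Let $s_0=\kappa^{1/2}$ and $s\in[s_0,2s_0]$. The graph of $P=\sfy(x,\sqrt{s^2-W})$ is the level curve $\hat H=V_0+s^2$, and $s/\Lambda\leq P\leq\Lambda s$. So $\sigma_P=V_0+s^2$ up to a negligible error. By Lemma~\ref{lem:test} and \eqref{eqn:AG}, the same holds for $K_G(\bar P)$. Therefore
\[ \int_\T\sfy\bigl(x,\sqrt{s^2-W(x)}\bigr)\,\rmd x-\mathsf c(s)\]
is negligible, uniformly in~$s$.

Fix $N\geq2$. Expand $\sfy=\sum a_j(x)z^j$ and $\mathsf c$ to order $N$, and expand each $(s^2-W)^{j/2}$ to order $N$ in $W/s^2=O(\Lambda s_0^2)$. We obtain a Laurent polynomial $\sum_{j=-2N}^Nd_js^j$ that is $O(\Lambda s_0^{N+1})$ on $[s_0,2s_0]$. Hence $d_j=O(\Lambda s_0^{N+1-j})$. But
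\[ d_{-3}=\sum_{j\text{ odd}}\binom{j/2}{(j+3)/2}\int a_j(-W)^{(j+3)/2}=-\frac18\int a_1W^2+O\Bigl(\Lambda\int|W|^3\Bigr),\]
with $a_1\geq1/\Lambda$ and $|W|\leq\Lambda\kappa^2$. Thus $\int W^2\leq\Lambda s_0^{N+4}$ for every $N$, and $W$ is negligible by interpolation.

\emph{Step 3.} The Poisson bracket $\{z,\hat H\}=\{z,W\}$ is negligible, and hence so is $z\circ G-z$. Since $z(x,0)^2=-V_0-W$, the continuous function $z(x,0)$ has negligible oscillation. So $z-z(x,0)$ is a slow integral of~$G$. Let $I$ be its normalisation. As $\psi$ commutes with $G$ and preserves area, $I\circ\psi$ is a normalised slow integral of $G$, too. By Lemma~\ref{lem:unique}, $I\circ\psi-I$ is negligible.
\end{proof}

\subsection{Growth of derivatives on the boundary}
Let $p_n/q_n$ be the convergents of $a$, and put $\theta_n=|q_na-p_n|$, so that $1/2q_{n+1}<\theta_n<1/q_{n+1}$. Let $m_n\leq\theta_n\leq M_n$ be the minimum and maximum of $|f^{q_n}-\id-p_n|$. By Yoccoz \cite{yoc}, in the form stated in \cite{fkh}, for every $k$ there is a $C$ such that, for large~$n$,
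\begin{equation}\label{eqn:yoccoz}
M_n\leq M_{n-1}\frac{\theta_n/\theta_{n-1}+CM_{n-1}^k}{1-CM_{n-1}^{1/2}},\qquad
m_n\geq m_{n-1}\frac{\theta_n/\theta_{n-1}-CM_{n-1}^k}{1+CM_{n-1}^{1/2}}.
\end{equation}
The proof of the next lemma uses the convexity method of Herman and Yoccoz.

\begin{lem}\label{lem:growth}
For every $k\geq1$ we have $\|D^kf^j\|\leq|j|^{o(1)}$ as $|j|\to\infty$.
\end{lem}

\begin{proof}
\emph{Step 1: $M_n/m_n=q_{n+1}^{o(1)}$.} Consider a subsequence with $\log q_{n+1}/\log q_n\to\infty$. Proposition~\ref{prop:res} applies with $q=q_n$ and $\eps=\theta_n$, and gives a normalised slow integral~$I$. The slow diffeomorphism $h$ with $h'=1/\partial_yI(\,\cdot\,,0)$ conjugates $f$ to the rotation by $a$, up to a negligible error. Hence $M_n/m_n$ is slow.

Given $\eta\in(0,1/4)$, there is thus an $N$ such that $M_n/m_n\leq q_{n+1}^\eta$ for all large $n$ with $q_{n+1}\geq q_n^N$. There are infinitely many such $n$, since $a$ is Liouville. For the other $n$ we have $\theta_n/\theta_{n-1}\geq q_n^{-N}$. If moreover $M_{n-1}\leq q_n^{-1/2}$, then \eqref{eqn:yoccoz} with $k=2N+2$ gives
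\[ M_n/m_n\leq(1+Cq_n^{-1/4})\,M_{n-1}/m_{n-1}.\]
Since $\sum q_n^{-1/4}<\infty$, induction from a large index of the first kind yields $M_n/m_n\leq2q_{n+1}^\eta$, and with it $M_n\leq q_{n+1}^{-1/2}$.

\emph{Step 2: the first derivative.} Put $\Gamma(j)=\max_{|i|\leq j}\|Df^i\|$. The first $q_{n+1}$ iterates of the arc from $x$ to $f^{q_n}(x)$ have disjoint interiors. So Denjoy's distortion estimate gives $\Gamma(q_{n+1})\leq CM_n/m_n$.

Let $q_n\leq j<q_{n+1}$ and $u_n=f^{q_n}-\id-p_n$, and fix a large~$L$. If $q_{n+1}\leq j^L$, then $\Gamma(j)\leq j^{o(1)}$. Otherwise $\|u_n'\|^2\leq4M_n\|u_n''\|\leq1/4j^2$ by Lemma~\ref{lem:poly}, and $\Gamma(j)\leq C\,\Gamma(q_n)$. Thus $\Gamma(j)=j^{o(1)}$.

\emph{Step 3: higher derivatives.} Put
\[ X_k(j)=1+\max_{0\leq i\leq j}\|D^kf^i\|,\qquad\gamma_k=\limsup_{j\to\infty}\frac{\log X_k(j)}{\log j}.\]
The Schwarzian derivative satisfies $\mathcal Sf^j=\sum_{i<j}(\mathcal Sf\circ f^i)(Df^i)^2$, and $\mathcal N=D\log Df^j$ satisfies $\mathcal N'=\mathcal Sf^j+\mathcal N^2/2$. At a maximum of $|\mathcal N|$ this gives $\mathcal N^2\leq j^{1+o(1)}$. Differentiating both identities repeatedly yields $\gamma_k\leq(k-1)/2$. By \eqref{eqn:interpol} with large $k$, we get $\|u_n'\|\leq q_{n+1}^{-1+o(1)}q_n^{1/2}$.

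Now let $k\geq2$ and $q_n\leq j\leq q_{n+1}q_n^{1/2}$. Then $(j/q_n)\|u_n'\|\leq j^{o(1)}$, as one sees separately for $q_{n+1}\leq j^2$ and $q_{n+1}>j^2$. Define $A$ by $A^{k-1}=jX_k(q_n)$. By interpolation, $(j/q_n)\|D^lu_n\|$ and $X_l(q_n)$ are at most $j^{o(1)}A^{l-1}$ for $1\leq l\leq k$.

For $g=f^{q_n}$, $i\leq j/q_n$ and $l\geq2$, the chain rule expresses $D^lg^i$ as a sum of $O(i)$ terms. Each is a product of a first derivative of an iterate, one factor $D^ru_n$ with $r\geq2$, and $r$ derivatives of an iterate of $g$ whose orders add up to~$l$. Induction on $l$ gives $\|D^lg^i\|\leq j^{o(1)}A^{l-1}$. Composing with an iterate of $f$ of order less than $q_n$, we find
\[ X_k(j)\leq j^{1+o(1)}X_k(q_n).\]

Given $j$, take the smallest $n$ with $j\leq q_{n+1}q_n^{1/2}$. Then $q_n\leq j$ and $q_{n-1}\leq j^{2/3}$. Applying the estimate twice, we obtain $X_k(j)\leq j^{2+o(1)}X_k(j^{2/3})$. Hence $\gamma_k\leq6$ for all~$k$. Since $\gamma_1=0$, interpolation shows that $\gamma_k=0$ for all~$k$. The bounds for negative $j$ follow by inversion.
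\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We claim that every sequence $\eps_\nu\to0^+$ has a subsequence along which $\psi$ has a slow integral.

Suppose first that, along a subsequence, there are slow $q$ and a $c>0$ with $\operatorname{dist}(qa,\Z)\leq\eps^c$. Then we apply Proposition~\ref{prop:res} with $\eps^c$ in place of $\eps$, which does not change the meaning of `slow' or `negligible'.

Otherwise, for every $c>0$ there is an $\eta(c)>0$ such that $\operatorname{dist}(qa,\Z)\geq\eps^c$ for $1\leq q\leq\eps^{-\eta(c)}$ and large~$\nu$. Then for every slow $w$, the equation
\[ u(x+a)-u(x)=w(x)-\textstyle\int w\]
has a slow solution up to a negligible error. Indeed, solve it for the Fourier modes up to $\eps^{-\eta(1)}$. For any $c$, the modes of $w$ beyond $\eps^{-\eta(c)}$ are negligible, and the others contribute at most $\Lambda\eps^{-c}$ to each norm of~$u$.

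Put $h=\frac1N\sum_{i<N}(f^i-ia)$, where $N\approx\eps^{-k(\nu)}$ and $k(\nu)\to\infty$ sufficiently slowly. By Lemma~\ref{lem:growth}, $h^{\pm1}$ is slow, and $h\circ f-h-a=(f^N-\id-Na)/N$ is negligible. After conjugating by $h^\#$, the induction in the proof of Lemma~\ref{lem:dio} goes through modulo negligible terms. It produces a power series with slow coefficients, and hence a slow integral. This proves the claim.

Now take $\eps_\nu=2^{-\nu}$. By the claim, for each $k$ and all large $\nu$ there is a polynomial $I=\sum_{j=1}^ku_j(x)y^j$ with the following properties: $u_1\geq\eps^{1/k}$, $\|u_j\|_{C^k}\leq\eps^{-1/k}$, and the Taylor coefficients of $I\circ\psi-I$ up to order $k$ have $C^k$-norm at most~$\eps^k$. Letting $k$ grow slowly with $\nu$ and normalising, we get a normalised slow integral $(I_\nu)$ for the whole sequence.

The shifted sequence $(I_{\nu+1})$ is another one. By Lemma~\ref{lem:unique}, $I_{\nu+1}-I_\nu$ is negligible. So the Taylor coefficients of $I_\nu$ converge in $C^\infty(\T)$, and the limit series $\sum_{j\geq1}u_j(x)y^j$ is $\psi$-invariant. We have $u_1\geq0$, and the normalisation gives $\max u_1\geq1$. Since $u_1\circ f=f'u_1$, the zero set of $u_1$ is closed and $f$-invariant. It is therefore empty by Denjoy's theorem. Borel's lemma now provides a formal first integral of~$\psi$.\qed

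\begin{thebibliography}{99}

\bibitem{abhs} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, Sharp systolic inequalities for Reeb flows on the three-sphere, \emph{Invent. Math.} \textbf{211} (2018), 687--778.

\bibitem{agz} P. Albers, H. Geiges and K. Zehmisch, Pseudorotations of the $2$-disc and Reeb flows on the $3$-sphere, arXiv:1804.07129.

\bibitem{ak} D. V. Anosov and A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trans. Moscow Math. Soc.} \textbf{23} (1970), 1--35.

\bibitem{ber} P. Bernard, Symplectic aspects of Mather theory, \emph{Duke Math. J.} \textbf{136} (2007), 401--420.

\bibitem{chl} V. Colin, K. Honda and F. Laudenbach, On the flux of pseudo-Anosov homeomorphisms, \emph{Algebr. Geom. Topol.} \textbf{8} (2008), 2147--2160.

\bibitem{dy} R. Douady and J.-C. Yoccoz, Nombre de rotation des diff\'eomorphismes du cercle et mesures automorphes, \emph{Regul. Chaotic Dyn.} \textbf{4} (1999), no.~4, 19--38.

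\bibitem{fk} B. Fayad and A. Katok, Constructions in elliptic dynamics, \emph{Ergodic Theory Dynam. Systems} \textbf{24} (2004), 1477--1520.

\bibitem{fkh} B. Fayad and K. Khanin, Smooth linearization of commuting circle diffeomorphisms, \emph{Ann. of Math. (2)} \textbf{170} (2009), 961--980.

\bibitem{fkr} B. Fayad and R. Krikorian, Herman's last geometric theorem, \emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)} \textbf{42} (2009), 193--219.

\bibitem{har} P. Hartman, On local homeomorphisms of Euclidean spaces, \emph{Bol. Soc. Mat. Mexicana (2)} \textbf{5} (1960), 220--241.

\bibitem{hwz} H. Hofer, K. Wysocki and E. Zehnder, The dynamics on three-dimensional strictly convex energy surfaces, \emph{Ann. of Math. (2)} \textbf{148} (1998), 197--289.

\bibitem{hut} M. Hutchings, Mean action and the Calabi invariant, \emph{J. Mod. Dyn.} \textbf{10} (2016), 511--539.

\bibitem{ler} E. Lerman, Contact cuts, \emph{Israel J. Math.} \textbf{124} (2001), 77--92.

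\bibitem{lr} F. Le Roux, L'ensemble de rotation local autour d'un point fixe, \emph{Ast\'erisque} \textbf{350} (2013).

\bibitem{ls} L. Liu and P. A. S. Salom\~ao, Regularization of global surfaces of section for Reeb flows: criteria, obstructions and applications, arXiv:2612.23723.

\bibitem{mat} J. N. Mather, Action minimizing invariant measures for positive definite Lagrangian systems, \emph{Math. Z.} \textbf{207} (1991), 169--207.

\bibitem{mvz} A. Monzner, N. Vichery and F. Zapolsky, Partial quasi-morphisms and quasi-states on cotangent bundles, and symplectic homogenization, \emph{J. Mod. Dyn.} \textbf{6} (2012), 205--249; arXiv:1111.0287.

\bibitem{mos} J. Moser, Monotone twist mappings and the calculus of variations, \emph{Ergodic Theory Dynam. Systems} \textbf{6} (1986), 401--413.

\bibitem{sib} K. F. Siburg, \emph{The Principle of Least Action in Geometry and Dynamics}, Lecture Notes in Math. \textbf{1844}, Springer, 2004.

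\bibitem{vit} C. Viterbo, Symplectic homogenization, \emph{J. \'Ec. polytech. Math.} \textbf{10} (2023), 67--140.

\bibitem{wat} N. Watanabe, Growth sequences for circle diffeomorphisms, \emph{Geom. Funct. Anal.} \textbf{17} (2007), 320--331.

\bibitem{yoc} J.-C. Yoccoz, Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne, \emph{Ann. Sci. \'Ecole Norm. Sup. (4)} \textbf{17} (1984), 333--359.

\bibitem{yoc95} J.-C. Yoccoz, Centralisateurs et conjugaison diff\'erentiable des diff\'eomorphismes du cercle, \emph{Ast\'erisque} \textbf{231} (1995), 89--242.

\end{thebibliography}

\end{document}
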